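\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,slashed}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\F{\mathbb F}\def\G{\mathbb G}
\def\TMF{\mathrm{TMF}}\def\tmf{\mathrm{tmf}}\def\KO{\mathrm{KO}}\def\KU{\mathrm{KU}}
\def\KOq{\mathrm{KO}(\!(q)\!)}\def\MString{\mathrm{MString}}\def\MSpin{\mathrm{MSpin}}
\def\MU{\mathrm{MU}}\def\BP{\mathrm{BP}}\def\Wit{\mathrm{Wit}}\def\ind{\mathrm{ind}}
\def\an{\mathrm{an}}\def\rel{\mathrm{rel}}\def\cA{\mathcal A}\def\cQ{\mathcal Q}
\def\sA{\mathsf A}\def\sB{\mathsf B}\def\sX{\mathsf X}\def\sY{\mathsf Y}\def\m{\mathfrak m}

\begin{document}

\title[The elliptic index theorem with integer coefficients]{Anomaly cancellation and the elliptic index theorem with integer coefficients}
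\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a class in $\KOq^n(X)$ lifts to $\TMF^n(X)$ if and only if its level-matched mod~$k$ index vanishes on every string $\Z/k$-manifold in $X$. This is the converse to the anomaly cancellation theorem of Tachikawa and Yamashita. We then show that a $\TMF$-class is determined by its image in $\KOq$ together with the Green--Schwarz extension of these indices to spin manifolds with string boundary. Such pairs have an analytic pushforward along families of string manifolds. It agrees with the Ando--Hopkins--Rezk pushforward, and so it determines the integral $\TMF$-index, including all torsion. After inverting $6$, the pairs that satisfy a product formula are a model for $\TMF$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Witten genus of a string manifold is the index of its Dirac--Ramond operator. The string orientation \cite{AHS,AHR} refines this genus to a topological index with values in topological modular forms. Berwick-Evans asked for the analytic half of this picture. He supplied it over $\C$ in \cite{BE1}, and later for an approximation $\KO_{\mathrm{MF}}$ built from real K-theory and modular forms \cite{BE2}. Both theories have chromatic height at most one: they vanish on finite complexes of type~$2$, whereas $\TMF$ does not.

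This paper gives an index theorem in $\TMF$ itself. The idea is to keep the Dirac--Ramond operator and to evaluate it on more test manifolds. In outline, the results are these.

\begin{enumerate}
\item[I:] A $q$-series $\xi$ of real K-theory classes on $X$ has a $\Q/\Z$-valued index on spin $\Z/k$-manifolds in $X$. The series $\xi$ comes from $\TMF$ exactly when this index vanishes on the string ones. See \S\ref{sec:I}.
\item[II:] A lift of $\xi$ to $\TMF$ gives an extension $\chi$ of the index to spin $\Z/k$-manifolds with string boundary. The pair $(\xi,\chi)$ determines the lift. See \S\ref{sec:II}.
\item[III:] Such pairs have an analytic pushforward and a geometric Thom isomorphism. These agree with the ones defined by the string orientation. See \S\ref{sec:III}.
\item[IV:] Away from $6$, a pair comes from $\TMF$ exactly when it satisfies a product formula. See \S\ref{sec:IV}.
\end{enumerate}

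Statements I--III hold over $\Z$, for all finite complexes and in all degrees. The necessity in I and the construction of $\chi$ in II are due to Tachikawa and Yamashita \cite{TY1,TY2}. The new content is that no further obstructions and no further invariants exist.

There are three limitations. We construct no field theories, so the Stolz--Teichner conjecture \cite{ST} is not settled here. At the primes $2$ and $3$ we have no explicit list of the extensions $\chi$ that occur for a given $\xi$. Finally, at those primes the invariant $\chi$ of the unit class involves a universal counterterm that index theory fixes only up to a finite group in each dimension. We take it from the string orientation; see Remark~\ref{rmk:counter}. Statements I and IV involve no such choice.

\subsection*{Organization of the paper}
Section~\ref{sec:context} reviews earlier work, and \S\ref{sec:results} states the theorems. The proofs need a supply of test manifolds, which we produce at height one in \S\ref{sec:one}, at height two in \S\ref{sec:two}, and in general in \S\ref{sec:glue}. The theorems are deduced in \S\ref{sec:proofs}. The results we quote are listed as (A1)--(A5) in the appendix.

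\subsection*{Conventions}
Throughout, $X$ is a finite pointed complex and (co)homology is reduced. Manifolds are given a disjoint basepoint. We write $\sigma\colon\MString\to\TMF$ for the string orientation, $\Phi\colon\TMF\to\KOq$ for evaluation at the Tate curve, and $\varphi$ for the Witten genus. For a real vector bundle $V$ put
\[
\Theta_q(V)=\bigotimes_{i\ge1}\mathrm{Sym}_{q^i}(V-\mathrm{rk}\,V).
\]
The Dirac--Ramond operator of a spin manifold $W$ is $\slashed D\otimes\Theta_q(TW)$. Its symbol defines the orientation $\Wit\colon\MSpin\to\KOq$. We abbreviate
\[
\cQ=\KOq/\TMF,\qquad d_j=576j-20\quad(j\in\Z).
\]
A \emph{torsion} spectrum at a prime $p$ is a finite spectrum whose identity map has $p$-power order.

\section{Context and motivation}\label{sec:context}

\subsection{The four questions}
In \cite[\S2.1]{BE1}, Berwick-Evans asks for a geometric model of $\TMF$, an analytic pushforward, geometric Thom classes, and a proof that the analytic and topological pushforwards agree. The $\KO_{\mathrm{MF}}$-index theorem of \cite{BE2} is an integral version at height at most one. It recovers the secondary invariants of Bunke and Naumann \cite{BN}. The map $\TMF\to\KO_{\mathrm{MF}}$ is neither injective nor surjective on homotopy groups. For instance, $\Delta$ lies in $\pi_{24}\KO_{\mathrm{MF}}$, while the smallest multiple of $\Delta$ coming from $\TMF$ is $24\Delta$ \cite{Ho}. Theorems~\ref{thm:I} and~\ref{thm:II} address the failures of surjectivity and injectivity in turn.

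\subsection{Test manifolds}
Sullivan described $\KO[1/2]$ by periodic homomorphisms on the bordism groups of $\Z/k$-manifolds \cite{Su}. Freed applied this description to families of Dirac operators \cite{Fr}, and Freed and Melrose proved the corresponding mod~$k$ index theorem \cite{FM}. Our model follows that pattern.

\subsection{Anomalies}
Tachikawa and Yamashita proved that the anomaly of a heterotic compactification vanishes when the internal theory defines a $\TMF$-class \cite{TY1}. They showed in \cite{TY2} that the resulting secondary map identifies $\cQ$ with a shift of the Anderson dual of $\TMF$, a form of Stojanoska's duality \cite{Sto}. They used this to pair $\TMF$ with spin manifolds with string boundary and to detect particular torsion classes.

To make that pairing detect everything, one must represent enough dual classes by manifolds. The closest earlier results are the surjectivity of $\MString\to\tmf$ on homotopy groups, announced by Hopkins and Mahowald \cite{Ho} and proved by Devalapurkar \cite{Dev}, and the $K(2)$-local study of $\MString$ in \cite{KL,LS}. We need classes on arbitrary complexes, together with control of their spin bordism classes.

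\section{Detailed statements of results}\label{sec:results}

\subsection{Results I: topological modularity is anomaly cancellation}\label{sec:I}
A $\Z/k$-manifold is a compact manifold whose boundary is identified with $k$ copies of one closed manifold. Such manifolds represent bordism with $\Z/k$-coefficients, and the colimit over $k$ is bordism with $\Q/\Z$-coefficients.

\begin{defn}
Let $\xi\in\KOq^n(X)$ and $W\in\Omega^{\rm Spin}_{n+d_j}(X;\Q/\Z)$. Since $d_j\equiv4\bmod8$, we have
\[
\langle\xi,\Wit(W)\rangle\in\pi_{d_j}(\KOq;\Q/\Z)\cong\Z(\!(q)\!)\otimes\Q/\Z .
\]
The \emph{level-matched index} $\ind_j(\xi;W)\in\Q/\Z$ is the constant term of $\Delta^{1-24j}\langle\xi,\Wit(W)\rangle$.
\end{defn}

This is an analytic quantity. After suspending $X$ we may assume $8\mid n$, so that $\xi$ is a series of virtual real bundles. For a $\Z/k$-manifold $f\colon W\to X$, let $V$ be the $q^0$-coefficient of $\Delta^{1-24j}\Theta_q(TW)f^*\xi$. By the mod~$k$ index theorem \cite{FM} and its real refinement \cite{Zh},
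\[
\ind_j(\xi;W)=\tfrac1{2k}\,\mathrm{index}_{\rm APS}(\slashed D_W\otimes V)\pmod\Z .
\]

\begin{thm}\label{thm:I}
A class $\xi\in\KOq^n(X)$ lies in the image of $\TMF^n(X)$ if and only if $\ind_j(\xi;N)=0$ for all $j$, all $k$, and all string $\Z/k$-manifolds $N\to X$ of dimension $n+d_j$.
\end{thm}

Modularity of $\xi$ is not assumed. It follows from the vanishing condition, as do the congruences that exclude $\Delta$.

\subsection{Results II: complete invariants}\label{sec:II}
Let $\Omega^\rel_*$ be the bordism theory of spin manifolds with string boundary. It is represented by $\MSpin/\MString$.

\begin{defn}
Let $\cA^n(X)$ be the group of pairs $(\xi,\chi)$, where $\xi\in\KOq^n(X)$ and $\chi$ is a sequence of homomorphisms
\[
\chi_j\colon\Omega^\rel_{n+d_j}(X;\Q/\Z)\to\Q/\Z\qquad(j\in\Z)
\]
such that $\chi_j$ restricts to $\ind_j(\xi;-)$ on $\Omega^{\rm Spin}_{n+d_j}(X;\Q/\Z)$.
\end{defn}

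Since $\Q/\Z$ is injective, Theorem~\ref{thm:I} says that $\xi$ lifts to $\TMF$ exactly when it is part of such a pair.

The orientations induce a map of $\MString$-modules $w\colon\MSpin/\MString\to\cQ$, which we fix (Lemma~\ref{lem:module}). Let $\alpha\colon\pi_{-20}(\cQ;\Q/\Z)\to\Q/\Z$ be the functional of (A2). Following \cite{TY2}, define
\[
\an\colon\TMF^n(X)\to\cA^n(X),\qquad \an(x)=(\Phi x,\chi^x),\qquad
\chi^x_j(W)=\alpha\big(\Delta^{-24j}\langle x,w(W)\rangle\big).
\]

\begin{thm}\label{thm:II}
The map $\an$ is injective for every $X$ and $n$.
\end{thm}

\begin{rmk}\label{rmk:counter}
Write $\an(1)=(1,\kappa)$ for the unit on a point. We call $\kappa$ the \emph{Green--Schwarz counterterm}. If the string boundary of $W$ is null-bordant, then $\kappa_j(W)$ is the level-matched index of the spin $\Z/k$-manifold obtained by capping it off. This determines $\kappa_j$ up to a character of a subgroup of
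\[
\Omega^{\rm String}_{d_j-1}(\mathrm{pt};\Q/\Z)\cong\Omega^{\rm String}_{d_j-2}(\mathrm{pt}).
\]
That group is finite, and only the primes $2$ and $3$ divide its order.
\end{rmk}

\subsection{Results III: the index theorem}\label{sec:III}
Let $\pi\colon M\to B$ be a family of closed string $m$-manifolds over a compact manifold. A cycle $W\to B$ pulls back to a cycle $\pi^*W=W\times_BM$ in $M$. Define
\[
\pi_!^{\an}\colon\cA^n(M)\to\cA^{n-m}(B),\qquad
(\xi,\chi)\mapsto\big(\mathrm{Ind}(\slashed D_{M/B}\otimes\Theta_q(T(M/B))\otimes\xi),\ \chi\circ\pi^*\big),
\]
where $\mathrm{Ind}$ is the analytic index of a family of Clifford-linear operators.

For a string vector bundle $V\to B$ of rank $r$, let $u_V$ be the Atiyah--Bott--Shapiro Thom class and let $\pitchfork$ denote transverse intersection with the zero section. Define
\[
\mathrm{Th}^\an\colon\cA^n(B)\to\cA^{n+r}(B^V),\qquad
(\xi,\chi)\mapsto\big(u_V\,\Theta_q(V)^{-1}\xi,\ \chi\circ{\pitchfork}\big).
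\]

\begin{thm}\label{thm:III}
These maps are well defined. If $\pi_!^{\rm top}$ and $\mathrm{Th}^{\rm top}$ are the maps in $\TMF$ defined by $\sigma$, then
\[
\an\circ\pi_!^{\rm top}=\pi_!^\an\circ\an,\qquad \an\circ\mathrm{Th}^{\rm top}=\mathrm{Th}^\an\circ\an .
\]
Moreover $\pi_!^{\rm top}(x)$ is the only class in $\TMF^{n-m}(B)$ with invariants $\pi_!^\an(\an(x))$.
\end{thm}

\begin{cor}
The index $\pi_!^{\rm top}(1)\in\TMF^{-m}(B)$ vanishes if and only if the Dirac--Ramond index bundle vanishes and $\kappa_j(W\times_BM)=0$ for all $j$ and all $W\in\Omega^\rel_{d_j-m}(B;\Q/\Z)$.
\end{cor}

\subsection{Results IV: a model away from $6$}\label{sec:IV}
Define $\cA^n(X;\Z[1/6])$ as before, but with $\xi\in\KOq^n(X)[1/6]$ and with $k$ prime to $6$. A pair satisfies the \emph{product formula} if
\[
\chi_j(M\times W)=\chi_{j+1}(M'\times W)
\]
whenever $M,M'$ are closed string manifolds, possibly empty, with $\dim M'=\dim M+576$ and $\varphi(M')=\Delta^{24}\varphi(M)$.

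\begin{thm}\label{thm:IV}
The map $\an$ identifies $\TMF^n(X)[1/6]$ with the group of pairs in $\cA^n(X;\Z[1/6])$ that satisfy the product formula.
\end{thm}

The target in this theorem is defined using only manifolds, vector bundles and Dirac operators.

All four theorems rest on the following statement, which we prove in \S\S\ref{sec:one}--\ref{sec:glue}. Put
\begin{align*}
\mathcal N&=\ker\big(\Omega^{\rm String}_*(X;\Q/\Z)\to\Omega^{\rm Spin}_*(X;\Q/\Z)\big),\\
\mathcal N'&=\ker\big(\TMF_*(X;\Q/\Z)\to\KOq_*(X;\Q/\Z)\big).
\end{align*}

\begin{prop}\label{prop:rep}\leavevmode
\begin{enumerate}
\item[(i)] Every $y\in\TMF_*(X;\Q/\Z)$ equals $\Delta^{-24j}\sigma(N)$ for some $j$ and some $N\in\Omega^{\rm String}_*(X;\Q/\Z)$.
\item[(ii)] If $y\in\mathcal N'$, one can choose $N\in\mathcal N$.
\item[(iii)] The map $\mathcal N\otimes_{\MString_*}\TMF_*\to\mathcal N'$ is an isomorphism away from $6$.
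\end{enumerate}
\end{prop}

\section{Test manifolds at height one}\label{sec:one}

In this section we localize at $p\in\{2,3\}$.

\subsection{A periodicity class}

\begin{lem}\label{lem:D}
There is $D\in\pi_*\MString$ with $\sigma(D)=\Delta^m$ for a positive multiple $m$ of $24$. When $p=2$, we can arrange that $D\equiv v_2^{4m}\bmod(2,v_1)$ in $\BP_*\MString$.
\end{lem}

\begin{proof}
For $p=3$ use the surjectivity in (A1). Let $p=2$. The ring $\MU_*\tmf$ contains Weierstrass coefficients $a_i$ of degree $2i\le12$, and the coaction on them is a Weierstrass change of variables \cite{Ma1}. Since $\MString\to\tmf$ is $15$-connected, the $a_i$ lift uniquely to $\MU_*\MString$ and satisfy the same coaction formulas there. So their discriminant $\Delta(a)$ is primitive. The congruences $a_1\equiv v_1\bmod 2$ and $a_3\equiv v_2\bmod(2,v_1)$ lift as well. Hence $\Delta(a)\equiv v_2^4\bmod(2,v_1)$.

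By (A3), the Adams--Novikov spectral sequence of $\MString$ has a horizontal vanishing line at a finite page. Its positive filtration is torsion. By the Leibniz rule, some power $\Delta(a)^m$ with $24\mid m$ survives to a class $D$. Finally $\sigma(D)=\Delta^m$, because $\pi_{24m}\TMF$ is torsion-free.
\end{proof}

Put $R=\MString_{(p)}[D^{-1}]$. By (A1), the map $\pi_*R\to\pi_*\TMF$ is surjective.

\subsection{Galois descent}
Let $G$ be one of $R$, $\TMF$, $\KOq$. Put
\[
G^1_*(Y)=\pi_*L_{K(1)}(G\wedge Y),\qquad \sB_G=\pi_0L_{K(1)}G,\qquad \sA_G=\pi_0L_{K(1)}(\KO\wedge G).
\]
The group $\Gamma=\Z_p^\times/\{\pm1\}\cong\Z_p$ acts on $\sA_G$ by Adams operations.

\begin{lem}\label{lem:one}
Each $\sA_G/p^a$ is faithfully flat over $\sB_G/p^a$ and equals $\sA_R\otimes_{\sB_R}\sB_G/p^a$. For torsion spectra $Y$ there are natural isomorphisms
\[
G^1_*(Y)\otimes_{\sB_G}\sA_G\cong\KO_*(Y)\otimes\sA_G,\qquad G^1_*(Y)\cong R^1_*(Y)\otimes_{\sB_R}\sB_G .
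\]
\end{lem}

\begin{proof}
Since $K(\Z,3)$ is $K(1)$-acyclic, $\MString\to\MSpin$ is a $K(1)$-equivalence. Also $L_{K(1)}\MSpin$ is a completed sum of copies of $\KO$. This follows from \cite{ABP} at $p=2$, and from the $\BP$-splitting at $p=3$. Therefore
\[
\pi_*L_{K(1)}(\KO\wedge G)=\pi_*\KO\otimes\sA_G\quad\text{with $\sA_G$ torsion-free}
\]
for $G=\MString$, and hence for $G=R$. The same formula holds for $\TMF$ by (A5), and for $\KOq$ because it is a flat $\KO$-module.

For $G=\MString$, the splitting shows that $\sA_G/p$ is a coinduced $\Gamma$-module. So the trace from the invariants of any open subgroup to the $\Gamma$-invariants is surjective. A finite $p$-group acting on an $\F_p$-algebra with surjective trace acts freely on geometric points. Thus $\sA_G/p^a$ is an ind-Galois extension of its invariants. Every discrete $\Gamma$-algebra over it is obtained by base change and is again ind-Galois.

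Now use the fiber sequence
\[
L_{K(1)}(G\wedge Y)\to\KO\wedge G\wedge Y\xrightarrow{\psi-1}\KO\wedge G\wedge Y
\]
for a generator $\psi$ of $\Gamma$. By Galois descent, $\psi-1$ is surjective on $\KO_*(Y)\otimes\sA_G$, and this module is extended from its invariants. In the same way $\sB_G/p^a=(\sA_G/p^a)^\Gamma$. This gives the first isomorphism. The second can be checked after tensoring with $\sA_G$.
\end{proof}

\begin{cor}\label{cor:one}
For torsion $Y$, the map $R^1_*(Y)\to\TMF^1_*(Y)$ is surjective and the map $\TMF^1_*(Y)\to\KOq_*(Y)$ is injective.
\end{cor}

\begin{proof}
By (A5), $\sB_\TMF/p=\F_p[\mathrm j^{\pm1}]$, where $\mathrm j=c_4^3/\Delta$. The image of $\pi_*R$ contains $c_4\Delta$ and $c_4^3/\Delta$, and $c_4$ is a power of $v_1$ modulo $p$. So $\sB_R/p^a\to\sB_\TMF/p^a$ is surjective, which gives the first claim.

The map $\F_p[\mathrm j^{\pm1}]\to\F_p(\!(q)\!)$ is injective. By flatness, $\sA_\TMF\to\sA_{\KOq}$ is injective modulo $p$. Both rings are torsion-free, so the map stays injective after tensoring with a finite $p$-group. The second claim follows.
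\end{proof}

\section{Test manifolds at height two}\label{sec:two}

Write $U=\MU\langle6\rangle$. It maps to $\MString$.

\subsection{Recovering a curve from its cubical structure}
Let a formal group over a ring $k$ have a coordinate $t$. Let $\partial$ be the invariant derivation with $\partial t(0)=1$, and let $\omega$ be the dual form. By \cite{AHS}, an orientation by $U$ gives a cubical structure. This is a meromorphic function
\[
g(x,y,z)=(\text{unit})\cdot\frac{t(x)\,t(y)\,t(z)\,t(x+y+z)}{t(x+y)\,t(x+z)\,t(y+z)} .
\]
For an elliptic curve $C$, it is the expansion of a rational function on $C^3$ with the indicated divisor. Define
\[
H(x,y)=\partial_z\log\big(g/t(z)\big)\big|_{z=0}=\sum_{i\ge-1}H_i(x)\,t(y)^i,\qquad H_i\in k(\!(t)\!).
\]
Let $b(g)$ be the coefficient of $t^{p-1}dt$ in $H_1\omega$.

\begin{lem}\label{lem:cube}\leavevmode
\begin{enumerate}
\item[(a)] Over a field, an isomorphism between the formal groups of two elliptic curves that preserves their cubical structures comes from an isomorphism of the curves.
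\item[(b)] For a supersingular curve in characteristic $p$, we have $b(g)\ne0$.
\item[(c)] If the orientation extends to $\MU$, then $b(g)\in(p,v_1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sX,\sY$ be Weierstrass functions on $C$ adapted to $\omega$. As a function of $x$, the rational function $H$ has only simple poles, at $0$ and $-y$, with residues $-1$ and $1$. So $H$ differs by a function of $y$ from
\[
\frac{\sY(x)-\sY(y)}{\sX(x)-\sX(y)}=-u^{-1}-\sX(x)\,u-\big(\sY(x)+a_1\sX(x)\big)u^2+O(u^3),\qquad u=-\frac{\sX(y)}{\sY(y)} .
\]
Hence $H_1=-\sX+\text{const}$, and $1,H_1,H_2$ span the same space as $1,\sX,\sY$. Thus $g$ determines the coordinate ring of $C\setminus0$ inside $k(\!(t)\!)$. This proves (a).

The forms $\omega$ and $\sX\omega$ span $H^1_{\rm dR}(C)$, which the Cartier operator maps onto $H^0(C,\Omega^1)$. If $C$ is supersingular, the operator kills $\omega$. So it sends $H_1\omega$ to a nonzero multiple $\beta\omega$, and $b(g)=\beta^p$. This proves (b).

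In (c), $g$ is the displayed quotient formed from another coordinate $\theta$. With $\zeta=\partial\theta/\theta$ we get $H=\zeta(x+y)-\zeta(x)-\zeta(y)+\text{const}$. Therefore $H_1\omega=d\zeta+\text{const}\cdot\omega$. The coefficient of $t^{p-1}dt$ in $d\zeta$ is divisible by $p$, and the one in $\omega$ lies in $(p,v_1)$.
\end{proof}

\subsection{Lifting an idempotent}
The next proof makes classes survive by raising them to $p$-power exponents, a device from nilpotence theory \cite{HS}.

\begin{prop}\label{prop:two}
Let $p\in\{2,3\}$, let $Z$ be a torsion spectrum with $K(1)_*Z=0$, and let $z\in\TMF_*Z$. Then $\Delta^{24j}z=\sigma(N)$ for some $j$ and some $N\in U_*Z$ that vanishes in $\MSpin_*Z$.
\end{prop}

\begin{proof}
We work $K(2)$-locally until the last paragraph. Let $E$ be Morava $E$-theory, $\m\subset E_0$ the maximal ideal, and $\G$ the extended stabilizer group. By (A5), $z$ comes from $L_*Z$ for a finite \'etale algebra $L$ with a ring map $f\colon L\to\TMF$. This map splits a factor $\TMF$ off $\TMF\wedge L$. If $e\in\pi_0(\TMF\wedge L)$ is the corresponding idempotent, then $f=\mathrm{tr}(e\cdot-)$.

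\emph{Step 1: an invariant lift modulo $\m$.} After extending scalars to $\overline\F_p$, the ring $E_0\TMF/\m$ consists of the locally constant functions on a profinite set. The points of this set are supersingular curves whose formal group is identified with that of $E_0/\m$. By Lemma~\ref{lem:cube}(a), the image of $E_0U/\m$ separates these points. So $E_0U/\m\to E_0\TMF/\m$ is surjective.

There is also $b\in E_0U/\m$ that becomes a unit in $E_0\TMF/\m$ and becomes zero in $E_0\MSpin/\m$. For $p=3$ use Lemma~\ref{lem:cube}(b,c), noting that $U\to\MSpin_{(3)}=\mathrm{MSO}_{(3)}$ factors through $\MU$. For $p=2$ take $b=1$, since $K(2)_*\MSpin=0$ by \cite{ABP}.

Lift $e/b$ to $E_0(U\wedge L)/\m$ and multiply by $b$. The result maps to $e$ over $\TMF$ and to $0$ over $\MSpin$. Its $\G$-orbit is finite, because $\G$ acts discretely. The product over the orbit is an invariant element $\bar y$ with the same two images.

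\emph{Step 2: a lift in homotopy.} Let $V=\mathrm{End}(Z)$. A power of $\m$ annihilates $E_*(U\wedge L\wedge V)$. So a high $p$-power of a lift of $\bar y$ gives an invariant element of $E_0(U\wedge L\wedge V)$. This element is central in the descent spectral sequence. A power of $p$ annihilates that spectral sequence, and it has a horizontal vanishing line at a finite page. By the Leibniz rule, a further $p$-power survives to a class $y\in\pi_0(U\wedge L\wedge V)$.

The images of $y$ over $\TMF$ and $\MSpin$ differ from $e$ and $0$ by elements of positive filtration. Such elements are nilpotent. Since $e$ is central and $p$ is nilpotent, one more $p$-power makes the images exactly $e$ and $0$.

\emph{Step 3: conclusion.} The map $\mathrm{tr}(y\cdot-)\colon L\to U\wedge V$ and the action of $V$ on $Z$ give a map $L\wedge Z\to U\wedge Z$. It lifts $f\wedge Z$ and becomes null in $\MSpin\wedge Z$. So $z$ has a lift to $\pi_*L_{K(2)}(U\wedge Z)$ that vanishes over $\MSpin$.

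By (A3), the $K(2)$-localizations of $U\wedge Z$ and $\MSpin\wedge Z$ are the telescopes of a $v_2$-self map of $Z$. Multiplying by a power of this map gives a class $N\in U_*Z$ that vanishes in $\MSpin_*Z$. The ring $\TMF_*(V)$ is finite in each degree, and the self map and $\Delta^{24}$ are commuting units in it. So suitable powers of the two agree.
\end{proof}

\section{Test manifolds in general}\label{sec:glue}

\subsection{Bounded torsion}
Let $p\in\{2,3\}$ and let $R$ be as in \S\ref{sec:one}. Since $\pi_7\MString=0$, there is $c\in\pi_8R$ reducing to the class $v_1^4$ (for $p=2$) or $v_1^2$ (for $p=3$) from $\pi_8(S/p)$. If $v$ is a $v_1$-self map of a torsion spectrum $Y$, then suitable powers of $c$ and $v$ agree on $R\wedge Y$, by nilpotence \cite{HS}. Inverting either gives $L_{K(1)}(R\wedge Y)$.

\begin{lem}\label{lem:bounded}
For each torsion spectrum $Y$, one power of $c$ annihilates all the $c$-power torsion in $R_*Y$.
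\end{lem}

\begin{proof}
Call $Y$ \emph{bounded} if the conclusion holds. Let $P$ be the finite even spectrum of (A3).

\emph{Step 1: $P\wedge Y$ is bounded.} We claim that $\Lambda=(\BP\wedge R)^\wedge_p$ is Landweber exact. For $p=3$ this holds because $\MString$ has free even homology.

For $p=2$, write $P(1)=\BP/2$ and $P(2)=\BP/(2,v_1)$. By Lemma~\ref{lem:D}, $v_2$ is a unit in $\BP_*R/(2,v_1)$. By (A4), $U\to\MString$ is surjective in $K(2)$-homology, and hence in $v_2^{-1}P(2)$-homology. Since $\BP_*U\to P(2)_*U$ is surjective, so is $P(1)_*R\to P(2)_*R$. Thus $v_1$ acts injectively on $P(1)_*R$. This group is then even, because $K(1)_*\MString$ is even. So $\pi_*\Lambda$ is torsion-free and $(2,v_1,v_2)$ is a regular sequence generating the unit ideal. This proves the claim.

By (A3), $R_*(P\wedge Y)$ embeds in $\BP_*(P\wedge Y)\otimes_{\BP_*}\pi_*\Lambda$. The finitely presented comodule $\BP_*(P\wedge Y)$ has bounded $v_1$-power torsion. By Landweber exactness, so does the tensor product.

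\emph{Step 2: $Y$ is bounded for $p=3$, and $C\eta\wedge Y$ is bounded for $p=2$.} Let $N$ be $L_{K(1)}R$ for $p=3$ and $L_{K(1)}R\wedge C\eta$ for $p=2$. By Lemma~\ref{lem:one}, the module endomorphisms of $N$ lie in even degrees. By induction over the cells of $P$, the module $N\wedge P$ is a sum of shifts of $N$. Smash with $Y$ and clear denominators. Then a power of $c$, acting on $R\wedge Y$ or on $R\wedge C\eta\wedge Y$ respectively, factors through a shift of the smash product with $P$. Now apply Step~1.

\emph{Step 3: a functor on modules.} From now on $p=2$, $\sB=\sB_R$ and $\sA=\sA_R$. Let $\mathcal C$ be the abelian category of graded $\Z[c]$-modules modulo those annihilated by a power of $c$. Call an object \emph{clean} if it is represented by a module without $c$-torsion. We must show that $R_*Y$ is clean.

Clean objects are closed under subobjects and extensions. A morphism to a clean object is determined by its localization at $c$. A map between finite $R$-modules that is defined after inverting $c$ induces a morphism in $\mathcal C$. In particular, $\sB$ acts on the objects
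\[
K_i(Y)=R_{i+8*}(C\eta\wedge Y),
\]
which are clean by Step~2. Write $K^1_i(Y)=R^1_i(C\eta\wedge Y)$ and $\mathbf B_a=K_0(S/2^a)$. By Lemma~\ref{lem:one}, $K^1_0(S/2^a)=\sB/2^a$, and $K_i(S/2^a)=0$ in $\mathcal C$ for odd $i$. Hence $\mathbf B_{a+1}/2^a=\mathbf B_a$.

Call a $\sB$-module $M$ of $2$-power exponent \emph{tame} if $M\otimes_\sB\sA\cong F\otimes\sA$ for a finite abelian group $F$. By descent, $M$ is finitely presented and each $2^iM/2^{i+1}M$ is finitely generated projective over $\sB/2$. Put
\[
\Psi(M)=M\otimes_\sB\mathbf B_a\in\mathcal C\qquad(a\gg0).
\]
This functor is right exact, and $\Psi(M)$ localizes to $M[c^{\pm1}]$. If $M'\subset M$ and $\Psi(M')$ is clean, then $\Psi(M')\to\Psi(M)$ is monic, because its localization is. For projective $\sB/2$-modules, $\Psi(M)$ is a summand of a power of $\mathbf B_1$. By induction, $\Psi$ takes tame modules to clean objects and preserves short exact sequences of tame modules.

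\emph{Step 4: $K_i(Y)\cong\Psi(K^1_i(Y))$.} Both $\eta$ and a power $2^a$ act as zero on $N\wedge Y$. So each $z\in K^1_i(Y)$ extends over $C\eta\wedge S/2^a$. This gives a morphism $\mathbf B_a\to K_i(Y)$ that localizes to multiplication by $z$. The target is clean, so these morphisms are unique and assemble to a natural map $\Psi(K_i^1(Y))\to K_i(Y)$.

For $Y=S/2$, this map is an isomorphism when $i=0$ and when $i$ is odd. The other degrees follow from an equivalence $\Sigma^2N\simeq N$. To obtain one, extend a generator of the free rank-one $\sB$-module $\pi_2N$ over $C\eta$. After smashing with $\KO$, this becomes an endomorphism $\beta(r+s\psi^{-1})$ of the completion of $\KU\otimes\sA$, where $\beta$ is the Bott class and $r+s$ is a unit. It is invertible, because $\psi^{-1}\equiv1\bmod2$.

By Lemma~\ref{lem:one}, the kernels in the long exact sequences for $K^1_*$ are tame. So both sides are homological in $Y$. Every torsion spectrum is built from $S/2$, so the five lemma completes this step.

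\emph{Step 5.} Consider the $\eta$-Bockstein spectral sequence of $R_*Y$ in $\mathcal C$. Its first page is $K_*(Y)$. After inverting $c$ and tensoring with $\sA$, it is the $\eta$-Bockstein spectral sequence of $\KO_*Y$ tensored with $\sA$. So its localized pages, cycles and boundaries are tame.

Suppose the page $E_r$ is $\Psi$ of its localization. It is then clean, so $d_r$ is $\Psi$ of its localization. By exactness of $\Psi$, the page $E_{r+1}$ is also $\Psi$ of its localization. Thus every page is clean. The quotient $\eta^sR_*Y/\eta^{s+1}R_*Y$ embeds in $E_{s+1}$, and $\eta^4=0$. So $R_*Y$ is clean.
\end{proof}

\subsection{The primes $2$ and $3$}

\begin{proof}[Proof of Proposition~\ref{prop:rep} at $p\in\{2,3\}$]
A $p$-primary class $y$ comes from $\TMF_*Y$, where $Y=X\wedge S/p^a$ for some $a$. Let $v$ be a $v_1$-self map of $Y$.

The image of $R_*Y$ in $\TMF_*Y$ is a $\TMF_*$-submodule, and $\TMF_*Y$ is finitely generated. By Corollary~\ref{cor:one}, the image contains $v^r\TMF_*Y$ for some $r$. By Lemma~\ref{lem:bounded}, some $v^s$ annihilates the $v$-power torsion in $R_*Y$.

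By Proposition~\ref{prop:two}, the reduction of $y$ lifts to $R_*(Y/v^{r+s})$. Reduce this lift to $R_*(Y/v^r)$. Its boundary in $R_*Y$ is $v^s$ times a $v$-power torsion class, so it vanishes. Hence the reduction comes from some $N\in R_*Y$, and $y-\sigma(N)\in v^r\TMF_*Y$. This proves (i).

If $y\in\mathcal N'$, enlarge $a$ so that $y$ vanishes in $\KOq_*Y$. By Corollary~\ref{cor:one}, $v^ry=0$ for some $r$. So $y$ comes from the fiber $Z$ of $v^r$, and $K(1)_*Z=0$. Proposition~\ref{prop:two} gives (ii).
\end{proof}

\subsection{The remaining primes}

\begin{proof}[Proof of Proposition~\ref{prop:rep} at $p\ge5$]
Localize at $p$, and write $R_*,S_*,T_*,K_*$ for the coefficient rings of $\MString$, $\MSpin$, $\TMF$ and $\KOq$. Choose a complex orientation of $\MString$. All four theories are Landweber exact; for the first two, this holds because they are wedges of suspensions of $\BP$. So their values on $X$ with $\Z/p^\infty$-coefficients are obtained by tensoring $M=\MU_*(X;\Z/p^\infty)$ over $\MU_*$. By (A1), every element of $T_*$ is a power of $\Delta^{-24}$ times an element from $R_*$. This proves (i), and shows that (iii) implies (ii).

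Let $M_0\subset M$ be the $v_1$-power torsion. By Landweber's filtration theorem, $v_1^{-1}M$ is a filtered colimit of iterated extensions of shifts of $v_1^{-1}\MU_*/p$. The map $v_1^{-1}R_*/p\to v_1^{-1}S_*/p$ is an isomorphism, since $\MString\to\MSpin$ is a $K(1)$-equivalence. The map $v_1^{-1}T_*/p\to K_*/p$ is injective, by the $q$-expansion principle. Therefore
\[
\mathcal N\subset M_0\otimes R_*,\qquad \mathcal N'=M_0\otimes T_* .
\]

Let $b\in R_{2p+2}$ be the coefficient $b(g)$ for the orientation $U\to\MString$. By Lemma~\ref{lem:cube}(c), $b\in(p,v_1)S_*$. So each element of $G=(M_0\otimes R_*)/\mathcal N$ is annihilated by a power of the ideal $(p,v_1,b)$. By Lemma~\ref{lem:cube}(b), this ideal generates the unit ideal of $T_*$. Hence $\mathrm{Tor}^{R_*}_i(G,T_*)=0$ for all $i$. It follows that $\mathcal N\otimes_{R_*}T_*=M_0\otimes T_*$, which is (iii).
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

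\begin{proof}[Proof of Theorem~\ref{thm:I}]
Let $u\in\cQ^n(X)$ be the image of $\xi$. Then $\xi$ lifts if and only if $u=0$. By Lemma~\ref{lem:dual}(a), this holds if and only if $\alpha\langle u,y\rangle=0$ for all $y\in\TMF_{n-20}(X;\Q/\Z)$. By Proposition~\ref{prop:rep}(i), these $y$ are exactly the classes $\Delta^{-24j}\sigma(N)$. For such a class, (A1) and (A2) give $\alpha\langle u,y\rangle=\ind_j(\xi;N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:II}]
Suppose $x\ne0$ and $\Phi x=0$. By Lemma~\ref{lem:dual}(c), there is $z\in\cQ_{n-20}(X;\Q/\Z)$ with $\alpha\langle x,z\rangle\ne0$. Its boundary $\partial z$ lies in $\mathcal N'$. By Proposition~\ref{prop:rep}(ii), $\partial z=\Delta^{-24j}\sigma(\partial W)$ for some $W\in\Omega^\rel_{n+d_j}(X;\Q/\Z)$.

So $z-\Delta^{-24j}w(W)$ comes from $\KOq_*(X;\Q/\Z)$. It pairs trivially with $x$, since $\Phi x=0$. Therefore $\chi^x_j(W)=\alpha\langle x,z\rangle\ne0$.
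\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:III}]
For every $\MString$-module $G$, the Thom isomorphism and the Pontryagin--Thom collapse give a map $\pi^*\colon G_d(B;\Q/\Z)\to G_{d+m}(M;\Q/\Z)$. It is natural in $G$. In the bordism theories it is the pullback of cycles, whose orientation we choose so that $\langle\pi_!x,z\rangle=\langle x,\pi^*z\rangle$.

Apply the families index theorem \cite{AS} to each power of $q$. It identifies the first component of $\pi_!^\an$ with the pushforward in $\KOq$ defined by $\Wit$. Hence $\ind_j(\pi_!\xi;W)=\ind_j(\xi;\pi^*W)$, so $\pi_!^\an$ is well defined.

By (A1), the first components of $\an(\pi_!^{\rm top}x)$ and $\pi_!^\an(\an(x))$ agree. Since $w$ is a module map,
\[
\langle\pi_!^{\rm top}x,w(W)\rangle=\langle x,w(\pi^*W)\rangle,
\]
so the second components agree as well. The same argument applies to Thom isomorphisms, because $u_V\Theta_q(V)^{-1}$ is the Thom class of $\Wit$. The last assertion is Theorem~\ref{thm:II}.
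\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IV}]
Away from $6$, the class $\sigma(M)$ is determined by $\varphi(M)$. So every pair $\an(x)$ satisfies the product formula.

Suppose $x\in\TMF^n(X)$ has trivial invariants away from $6$. After multiplying by a power of $6$ we have $\Phi x=0$. Then $x$ is torsion, and we may assume that its order is prime to $6$. Now $\chi^x$ also vanishes on $2$- and $3$-primary cycles, so $x=0$ by Theorem~\ref{thm:II}.

Conversely, let $(\xi,\chi)$ satisfy the product formula. We may assume that $\xi$ is integral. String cycles vanish in $\Omega^\rel_*$, so $\ind_j(\xi;-)$ vanishes on those with $k$ prime to $6$. By the proof of Theorem~\ref{thm:I} and Lemma~\ref{lem:dual}(a), $\xi$ lifts to $\TMF^n(X)[1/6]$. Subtracting a lift, we may assume $\xi=0$.

Each $\chi_j$ now factors through $\mathcal N[1/6]$. The product formula says that these homomorphisms annihilate $(\ker\varphi)\mathcal N$, and that they are compatible under multiplication by a manifold of genus $\Delta^{24}$. So they define a homomorphism on the degree $n-21$ part of $\mathcal N\otimes_{\MString_*}\TMF_*[1/6]$. By Proposition~\ref{prop:rep}(iii), this is $\mathcal N'_{n-21}[1/6]$.

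This group has bounded exponent. Indeed it vanishes for spheres, and a nonzero multiple of the identity of $X$ factors stably through a wedge of spheres. By Lemma~\ref{lem:dual}(b), the homomorphism is the pairing with some $u\in\cQ^{n-1}(X)$. Let $\delta u\in\TMF^n(X)$ be its coboundary. By Lemma~\ref{lem:dual}(d), $\an(\pm\delta u)=(0,\chi)$.
\end{proof}

\appendix
\section{Background}

\subsection{Quoted results}

\begin{enumerate}
\item[(A1)] The maps $\sigma$ and $\Phi$ are $E_\infty$-maps, and $\Phi\sigma$ is homotopic to the restriction of $\Wit$ \cite{AHR,HL,TY2}. On $\MU\langle6\rangle$, the map $\sigma$ induces the cubical structure of each elliptic curve \cite{AHS,AHR}. The map $\MString\to\tmf$ is $15$-connected \cite{Hi} and surjective on homotopy groups \cite{Dev}. The ring $\pi_*\TMF=\pi_*\tmf[\Delta^{-24}]$ is noetherian. Its torsion has bounded exponent and vanishes in degrees divisible by $576$, and the quotient by torsion embeds in the integral weakly holomorphic modular forms \cite{BR}.

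\item[(A2)] There is a map $\cQ\to\Sigma^{-20}I_\Z$ that restricts on $\pi_{-20}\KOq=2\Z(\!(q)\!)$ to the constant term of $\frac12\Delta\cdot(-)$. Its adjoint is an equivalence of $\TMF$-modules $\cQ\simeq\Sigma^{-20}I_\Z\TMF$ \cite{TY2}. We write $\alpha$ for its effect with $\Q/\Z$-coefficients.

\item[(A3)] At each prime there is a nonzero finite spectrum $P$ with even cells such that $\MU\langle6\rangle\wedge P$ is a wedge of suspensions of $\BP$. At odd primes $\MString$ has free even homology, and for $p\ge5$ it is itself such a wedge \cite{HR}.

Consequently, if $G$ is a $p$-local $\MU\langle6\rangle$-module, then $G\wedge P$ is a retract of a $\BP$-module, and $G$ lies in the thick subcategory it generates \cite{HS}. So the Adams--Novikov spectral sequence of $G$ has a horizontal vanishing line at a finite page. Also $v_2^{-1}(G\wedge Z)=L_{K(2)}(G\wedge Z)$ for $Z$ of type at least $2$, since this holds for $\BP$-modules.

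\item[(A4)] At $p=2$, the map $K(2)_*BU\langle6\rangle\to K(2)_*B\mathrm{String}$ is surjective \cite{KL}.

\item[(A5)] Let $p\in\{2,3\}$. Then $\pi_0L_{K(1)}\TMF=\Z_p[\mathrm j^{\pm1}]^\wedge_p$, and $\pi_*L_{K(1)}(\KO\wedge\TMF)$ is $\pi_*\KO$ tensored with a torsion-free ring in degree zero. Also $L_{K(2)}\TMF=E^{hF}$ for a finite subgroup $F\subset\G$ \cite{Beh}. This is the $K(2)$-local colimit of the finite \'etale algebras $E^{hH}$ over the open subgroups $H\supset F$. The $K(2)$-local descent spectral sequence for $E$ has a horizontal vanishing line at a finite page \cite{DH,Ma2}.
\end{enumerate}

\subsection{The relative orientation}

\begin{lem}\label{lem:module}
The map $\Wit$ underlies a map of $\MString$-modules $\MSpin\to\KOq$ extending $\Phi\sigma$. It therefore induces a module map $w$ on cofibers.
\end{lem}

\begin{proof}
Use the arithmetic square for $\KOq$. Each $p$-completion of $\KOq$ is $K(1)$-local, and $\MString\to\MSpin$ is a $K(1)$-equivalence. So $\Phi\sigma$ extends uniquely after $p$-completion, both as a module map and as a map of spectra. Rationally $\MSpin$ is a free $\MString$-module, so module maps to rational targets are determined by their effect on homotopy groups. The completed maps therefore glue with the rational module map that induces $\pi_*\Wit$.

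The result agrees with $\Wit$ after completion and after rationalization. Their difference lies in the image of $[\MSpin,\Sigma^{-1}(\prod_p\KOq^\wedge_p)_\Q]$, which vanishes for degree reasons.
\end{proof}

\subsection{Anderson pairings}

\begin{lem}\label{lem:dual}\leavevmode
\begin{enumerate}
\item[(a)] If $u\in\cQ^n(X)$ pairs trivially with $\TMF_{n-20}(X;\Q/\Z)$ under $\alpha$, then $u=0$. If it pairs trivially with the part of order prime to $6$, then a power of $6$ annihilates $u$.
\item[(b)] Every homomorphism to $\Q/\Z$ from a subgroup of bounded exponent in $\TMF_{n-20}(X;\Q/\Z)$ is the pairing with some $u\in\cQ^n(X)$.
\item[(c)] Every nonzero $x\in\TMF^n(X)$ pairs nontrivially with $\cQ_{n-20}(X;\Q/\Z)$.
\item[(d)] For $u\in\cQ^*(X)$ and $z\in\cQ_*(X;\Q/\Z)$, we have $\langle\delta u,z\rangle=\pm\langle u,\partial z\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
A nonzero multiple of the identity of $X$ factors stably through a wedge of spheres. So by (A1), each $\TMF_d(X)$ is the sum of a free abelian group $F_d$ and a group $T_d$ of bounded exponent. The same holds in cohomology. Put $d=n-20$. By (A2) there are exact sequences
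\begin{gather*}
0\to\mathrm{Hom}(T_{d-1},\Q/\Z)\to\cQ^n(X)\to\mathrm{Hom}(F_d,\Z)\to0,\\
0\to F_d\otimes\Q/\Z\to\TMF_d(X;\Q/\Z)\to T_{d-1}\to0,
\end{gather*}
and the pairing induces evaluation on the outer terms. This gives (a).

For (b), let $k$ be the exponent and extend the homomorphism to all the $k$-torsion. Its restriction to $F_d\otimes\frac1k\Z/\Z$ lifts to a map $F_d\to\Z$. After subtracting a corresponding $u$, the homomorphism factors through a subgroup of $T_{d-1}$, and so it extends to $T_{d-1}$.

For (c), choose $k$ that does not divide $x$. By (A2), $\cQ_{n-20}(X;\Z/k)$ is the full character group of $\TMF^n(X;\Z/k)$, so it detects $x$.

For (d), let $I$ be the fiber of $\Phi$. The multiplication of $\KOq$ is unital on both sides, so the two multiplications $I\wedge_\TMF I\to I$ are homotopic. This is the stated identity.
\end{proof}

\begin{thebibliography}{AHR}
\bibitem[ABP]{ABP} D.~W. Anderson, E.~H. Brown and F.~P. Peterson, \emph{The structure of the Spin cobordism ring}, Ann. of Math. 86 (1967).
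\bibitem[AHR]{AHR} M.~Ando, M.~J. Hopkins and C.~Rezk, \emph{Multiplicative orientations of KO-theory and of the spectrum of topological modular forms}, preprint (2010).
\bibitem[AHS]{AHS} M.~Ando, M.~J. Hopkins and N.~P. Strickland, \emph{Elliptic spectra, the Witten genus and the theorem of the cube}, Invent. Math. 146 (2001).
\bibitem[AS]{AS} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators V}, Ann. of Math. 93 (1971).
\bibitem[Beh]{Beh} M.~Behrens, \emph{The construction of tmf}, in: Topological modular forms, Amer. Math. Soc. (2014).
\bibitem[BE1]{BE1} D.~Berwick-Evans, \emph{Supersymmetric field theories and the elliptic index theorem with complex coefficients}, Geom. Topol. 25 (2021).
\bibitem[BE2]{BE2} D.~Berwick-Evans, \emph{How do field theories detect the torsion in topological modular forms?}, arXiv:2303.09138.
\bibitem[BR]{BR} R.~R. Bruner and J.~Rognes, \emph{The Adams spectral sequence for topological modular forms}, Amer. Math. Soc. (2021).
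\bibitem[BN]{BN} U.~Bunke and N.~Naumann, \emph{Secondary invariants for string bordism and tmf}, arXiv:0912.4875.
\bibitem[Dev]{Dev} S.~K. Devalapurkar, \emph{The Ando--Hopkins--Rezk orientation is surjective}, preprint (2019).
\bibitem[DH]{DH} E.~S. Devinatz and M.~J. Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004).
\bibitem[Fr]{Fr} D.~S. Freed, \emph{$\Z/k$-manifolds and families of Dirac operators}, Invent. Math. 92 (1988).
\bibitem[FM]{FM} D.~S. Freed and R.~B. Melrose, \emph{A mod $k$ index theorem}, Invent. Math. 107 (1992).
\bibitem[Hi]{Hi} M.~A. Hill, \emph{The string bordism of $BE_8$ and $BE_8\times BE_8$ through dimension 14}, Illinois J. Math. 53 (2009).
\bibitem[HL]{HL} M.~A. Hill and T.~Lawson, \emph{Topological modular forms with level structure}, Invent. Math. 203 (2016).
\bibitem[Ho]{Ho} M.~J. Hopkins, \emph{Algebraic topology and modular forms}, Proceedings of the ICM, Beijing (2002).
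\bibitem[HS]{HS} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).
\bibitem[HR]{HR} M.~Hovey and D.~C. Ravenel, \emph{The 7-connected cobordism ring at $p=3$}, Trans. Amer. Math. Soc. 347 (1995).
\bibitem[KL]{KL} N.~Kitchloo and G.~Laures, \emph{Real structures and Morava K-theories}, K-Theory 25 (2002).
\bibitem[LS]{LS} G.~Laures and B.~Schuster, \emph{Towards a splitting of the $K(2)$-local string bordism spectrum}, Proc. Amer. Math. Soc. 147 (2019).
\bibitem[Ma1]{Ma1} A.~Mathew, \emph{The homology of tmf}, Homology Homotopy Appl. 18 (2016).
\bibitem[Ma2]{Ma2} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).
\bibitem[Sto]{Sto} V.~Stojanoska, \emph{Duality for topological modular forms}, Doc. Math. 17 (2012).
\bibitem[ST]{ST} S.~Stolz and P.~Teichner, \emph{Supersymmetric field theories and generalized cohomology}, Proc. Sympos. Pure Math. 83 (2011).
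\bibitem[Su]{Su} D.~Sullivan, \emph{Geometric topology: localization, periodicity and Galois symmetry}, MIT notes (1970).
\bibitem[TY1]{TY1} Y.~Tachikawa and M.~Yamashita, \emph{Topological modular forms and the absence of all heterotic global anomalies}, arXiv:2108.13542.
\bibitem[TY2]{TY2} Y.~Tachikawa and M.~Yamashita, \emph{Anderson duality of topological modular forms and its differential-geometric manifestations}, arXiv:2305.06196.
\bibitem[Zh]{Zh} W.~Zhang, \emph{On the mod $k$ index theorem of Freed and Melrose}, J. Differential Geom. 43 (1996).
\end{thebibliography}

\end{document}
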